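\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spn}{span}
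\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Pourchet's theorem for matrices]{Pourchet's theorem for matrix polynomials over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the least number $g(n)$ such that every positive semidefinite $n\times n$ matrix over $\QQ[x]$ is of the form $\bB^T\bB$, where $\bB$ is a $g(n)\times n$ matrix over $\QQ[x]$. Pourchet proved in 1971 that $g(1)=5$. We show that $g(n)=n+5$ for $n=2,3,4$ and that $g(n)=n+7$ for $n\ge5$. The value $g(2)=7$ is due to a reciprocity obstruction, since six rows suffice over every completion of $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric $n\times n$ matrix $\bA$ over $\QQ[x]$ is \textit{positive semidefinite} if $\bA(\xi)$ is positive semidefinite for every $\xi\in\RR$. Write $g(n)$ for the least $m$ such that every such matrix has a factorization
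$$\bA=\bB^T\bB,\qquad \bB\in\QQ[x]^{m\times n}.$$
Equivalently, $g(n)$ is the number of squares of linear forms needed to express every positive semidefinite quadratic form in $n$ variables over $\QQ[x]$. The scalar case was settled by Pourchet \cite{po}:

\begin{introthm}
\label{thma}
Every $f\in\QQ[x]$ which is nonnegative on $\RR$ is a sum of five squares in $\QQ[x]$, and $x^2+7$ is not a sum of four squares. Thus $g(1)=5$.
\end{introthm}

The problem of computing such invariants goes back to Mordell \cite{mo}, who showed that the answer over $\QQ$ is $n+3$. It was studied for general fields in \cite{blop} and for polynomial rings in \cite{frs}. Over $\RR[x]$ the answer is $n+1$; see \cite{bpsv}. Over $\QQ[x]$, the theorem of Fernando, Ruiz and Scheiderer \cite{frs} gives $g(n)\le8n$, and applying Theorem \ref{thma} to a diagonalization gives $g(n)\le5n$. Benoist \cite{be} recently extended Theorem \ref{thma} to function fields of curves over number fields. His representation theorem, like Pourchet's, concerns the representation of one function by a form with constant coefficients. We know of no earlier computation of $g(n)$ for any $n\ge2$, and of no earlier proof that $g(n)-n$ is bounded. In Section \ref{sec8} we will prove the following.

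\begin{introthm}
\label{thmb}
We have that:
\begin{enumerate}
\item $g(n)=n+5$ for $n=2,3,4$.
\item $g(n)=n+7$ for every $n\ge5$.
\end{enumerate}
The same numbers are obtained if the entries of $\bB$ are allowed to lie in $\QQ(x)$.
\end{introthm}

The sequence $g(1),g(2),\ldots$ is therefore $5,7,8,9,12,13,14,\ldots$. Its two jumps have different causes. The jump at $n=5$ is $2$-adic; see Example \ref{ex12}. The jump at $n=2$ is global. Example \ref{ex7} shows that the matrix
$$\left[\begin{array}{cc}x^2+31&0\\0&(x^2+31)(x^2+32)\end{array}\right]$$
needs seven rows, although six suffice over $\RR(x)$ and over every $\QQ_p(x)$.

In Section \ref{sec2} we translate the problem into one about diagonal forms over $\QQ(x)$. The upper bound in assertion (1) is proved in Section \ref{sec3}, and both lower bounds in Section \ref{sec4}.

The longest part of the proof is the upper bound in assertion (2). We show that every positive definite form of dimension eight over $\QQ(x)$ represents every positive element; see Theorem \ref{universal}. After fixing the degrees of the unknown polynomials, this is a system of $R$ quadratic equations in roughly $9R/2$ rational variables, and we solve it by the circle method. Birch \cite{bi} needs a number of variables quadratic in $R$, and Rydin Myerson \cite{rm} treats smooth systems in at least $9R$ variables. Kim and Yeon \cite{ky} recently reached $4R+1$ variables for smooth systems, by bounding the exponential sums in terms of heights of lattices and estimating moments of these heights. Sections \ref{sec5} and \ref{sec6} use the same strategy, together with an averaging argument of Eskin, Margulis and Mozes \cite{emm}. Our systems are singular, so we prove the moment estimate under an inequality for subspaces instead of smoothness. The required local solutions are constructed in Section \ref{sec7}.

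\section{Positive forms}
\label{sec2}

Write $F=\QQ(x)$. Quadratic forms over fields are nondegenerate, $\qf{a_1,\ldots,a_n}$ is the diagonal form, $m\qf1$ is the sum of $m$ squares, and $\varphi\subseteq\psi$ means that $\varphi$ is isometric to a subform of $\psi$. We reserve the letter $\pi$ for the Pfister form $8\qf1$.

A polynomial is \textit{positive} if it is strictly positive on $\RR$. A form over $F$ is \textit{positive} if it has a diagonalization whose entries are positive polynomials. A nonzero element of $F$ with no negative values on $\RR$ is a square times a positive polynomial, which can be taken in $\ZZ[x]$ and without multiple roots. In particular, subforms of positive forms are positive.

We use Witt cancellation and the following facts. For (Q1)--(Q4) see \cite[Chapters VI, IX, X]{lam}.
\begin{enumerate}
\item[(Q1)] An isotropic Pfister form is hyperbolic. If a Pfister form $\rho$ represents $c\ne0$, then $c\rho\cong\rho$. If a Pfister neighbour of $\rho$ is a subform of an anisotropic Pfister form, then the latter is the product of $\rho$ and a Pfister form.
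\item[(Q2)] (Springer) Let $\varphi_1,\varphi_2$ be diagonal forms with unit entries over $K((t))$, where $K$ has characteristic zero. Then $\varphi_1\perp t\varphi_2$ is anisotropic iff both reductions $\bar\varphi_1,\bar\varphi_2$ are. Their Witt classes, the first and the second residue, depend only on the Witt class of $\varphi_1\perp t\varphi_2$.
\item[(Q3)] (Milnor) A form over $F$ whose second residues at all irreducible polynomials vanish is Witt equivalent to a form defined over $\QQ$.
\item[(Q4)] (Hasse--Minkowski) A form over a number field is isotropic iff it is isotropic over every completion. Over a $p$-adic field, forms of dimension at least five are isotropic, and so are forms of dimension at least three with unit entries if $p$ is odd. A quaternion algebra over $\QQ_p$ splits in every extension of even degree.
\item[(Q5)] A smooth quadric with a rational point is a rational variety, so it satisfies weak approximation with respect to any finite set of inequivalent discrete valuations.
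\item[(Q6)] Every form of dimension nine over $\QQ_p(x)$ is isotropic (\cite{ps} for odd $p$, \cite{le} for all $p$). Every form of dimension at least three over $\RR(x)$ which is indefinite at all orderings is isotropic (Witt; see \cite{pf}).
\end{enumerate}

The first assertion of the next lemma is a well-known matrix version of the theorem of Cassels. We include its short proof.

\begin{lem}
\label{reduction}
\
\begin{enumerate}
\item If $\bA\in\QQ[x]^{n\times n}$ equals $\bC^T\bC$ for some $\bC\in F^{m\times n}$, then it equals $\bB^T\bB$ for some $\bB\in\QQ[x]^{m\times n}$.
\item $g(n)$ is the least $m$ such that $\varphi\subseteq m\qf1$ for every positive form $\varphi$ of dimension $n$.
\item $g(n+1)\ge g(n)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $L_0=\QQ[x]^m$, and let $\#$ denote the dual of a $\QQ[x]$-lattice with respect to the dot product on $F^m$. If $f$ is a common denominator of the entries of $\bC$, then $L=\bC\,\QQ[x]^n+fL_0$ satisfies $L\subseteq L^\#$. Put $M=L+(L^\#\cap L_0)$. By the modular law, $M^\#=L^\#\cap(L+L_0)=M$. Harder's theorem \cite[Chapter 6, \S3]{sc} says that a unimodular lattice over $\QQ[x]$ is extended from a form over $\QQ$. In our case this form becomes $m\qf1$ over $F$, so it is $m\qf1$ over $\QQ$. Hence $M$ has an orthonormal basis. The coordinates of the columns of $\bC$ in this basis give $\bB$.

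(2) Over $F$, a positive semidefinite matrix is congruent to the sum of a zero matrix and a positive form $\varphi$ of dimension at most $n$. It factors over $F$ with $m$ rows iff $\varphi\subseteq m\qf1$. Every positive form arises in this way, so the claim follows from (1).

(3) If $\varphi\perp\qf1\subseteq m\qf1$, then $\varphi\subseteq(m-1)\qf1$ by cancellation.
\end{proof}

\section{Forms of dimension four}
\label{sec3}

Positive polynomials have even degree. As in Pourchet's work, the degree modulo four decides how hard the problem is.

\begin{prop}
\label{even}
If $f_1,\ldots,f_4$ are positive polynomials and $\deg(f_1f_2f_3f_4)$ is divisible by four, then $\qf{f_1,f_2,f_3,f_4}\subseteq\pi$.
\end{prop}

\begin{proof}
We may assume that $f_i\in\ZZ[x]$. Write $a=f_1f_2$, $b=f_1f_3$ and $d=(x^2+1)^2f_1f_2f_3f_4$, so that $f_1\qf{f_1,f_2,f_3,f_4}\cong\qf{1,a,b,abd}$. By Theorem \ref{thma} and (Q1), $f_1\pi\cong\pi$. It therefore suffices to show that $\qf{1,a,b,abd}\subseteq\pi$.

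The polynomial $G=a^2b^2d$ has degree $4k>0$. Let $a_0,b_0,G_0$ be the leading coefficients of $a,b,G$, and let $S$ be the set of primes dividing $2a_0b_0$. For a positive integer $\lambda$, put
$$c=\lambda^2G-1,\qquad \rho=\qf{1,a,b,ab}.$$
Every root $\theta\in\overline\QQ_p$ of $c$ satisfies $|G(\theta)|_p=|\lambda|_p^{-2}$, so all the roots are large when $v_p(\lambda)$ is large. Hence we can choose $\lambda$ such that $c$ is positive and the following hold for every $p\in S$ and every such root:
\begin{itemize}
\item $a(\theta)/a_0$ and $b(\theta)/b_0$ are squares in $\QQ_p(\theta)$,
\item $4k\,v_p(\theta)=-2v_p(\lambda)-v_p(G_0)$, and this integer is not divisible by four.
\end{itemize}

We claim that $\rho(\theta)$ is isotropic over $\QQ(\theta)$ for every root $\theta$ of $c$. This field has no real places, so by (Q4) it suffices to consider the fields $\QQ_p(\theta)$. If $p\in S$, then $v_p(\theta)$ has even denominator, so $\QQ_p(\theta)$ has even degree over $\QQ_p$. Therefore $\rho(\theta)\cong\qf{1,a_0,b_0,a_0b_0}$ is isotropic. If $p\notin S$ and $|\theta|_p\le1$, then the equation $\lambda^2G(\theta)=1$ shows that $a(\theta)$ and $b(\theta)$ are units. If $p\notin S$ and $|\theta|_p>1$, then they are equal to the units $a_0$ and $b_0$ up to squares. In both cases $\rho(\theta)$ is isotropic, since $p$ is odd. This proves the claim.

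Consider the Pfister form $\tau=\rho\perp c\rho$. It is hyperbolic over the completion of $F$ at every irreducible factor of $c$, by the claim. It is also hyperbolic at every irreducible factor of $ab$, because $c\equiv-1$ modulo $ab$. At all other irreducible polynomials its entries are units. By (Q3), $\tau$ is Witt equivalent to a constant form, and the first residue at $x=0$ shows that we can take $\tau(0)$. This is a positive definite $3$-fold Pfister form over $\QQ$, so it is isometric to $\pi$. Hence $\tau\cong\pi$.

Finally, $1+c=(\lambda ab)^2d$, so $\qf{ab,abc}$ represents $abd$. It follows that $\qf{1,a,b,abd}\subseteq\qf{1,a,b,ab,abc}\subseteq\tau$.
\end{proof}

\begin{cor}
\label{nine}
$g(4)\le9$.
\end{cor}

\begin{proof}
Let $\varphi=\qf{f_1,\ldots,f_4}$ with positive polynomials $f_i$. By (Q4), there exist $\gamma_i\in\QQ$ with $\sum\gamma_i^2f_i(0)=1$. The polynomial $\sum\gamma_i^2f_i$ is positive and is represented by $\varphi$. After changing the diagonalization, we may thus assume that $f_1(0)=1$. By Proposition \ref{even}, we may also assume that $\deg(f_1f_2f_3f_4)\equiv2\pmod4$.

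Write $\ell=1+f_1'(0)x/2$. Then $r=(f_1-\ell^2)/x^2$ is a polynomial of degree at most $\deg f_1$. For a large integer $C$, the polynomial $h=r+(2C+C^2x^2)f_1$ is positive, has degree $\deg f_1+2$, and satisfies
$$(1+Cx^2)^2f_1=\ell^2+x^2h.$$
Therefore $\varphi\subseteq\qf1\perp\qf{h,f_2,f_3,f_4}$, and Proposition \ref{even} applies to the second summand.
\end{proof}

\section{Lower bounds}
\label{sec4}

\begin{ex}
\label{ex12}
Let $f=x^2+7$ and $\varphi=\qf{7,f,f,f,f}$. Then $\varphi\not\subseteq11\qf1$.
\end{ex}

\begin{proof}
Suppose that $\varphi\perp\psi\cong11\qf1$, so that $\dim\psi=6$. Since $-7$ is a square in $\QQ_2$, the field $F$ embeds in $K=\QQ_2((t))$ with $t=x-\sqrt{-7}$, and $f$ is a uniformizer of $K$. Over $K$, the form $\pi$ is hyperbolic and $\qf{-7}\cong\qf1$. Hence $\psi$ is Witt equivalent to $4\qf1\perp(-f)\cdot4\qf1$. This form has dimension eight and is anisotropic by (Q2), a contradiction.
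\end{proof}

The next example shows that the degree condition in Proposition \ref{even} cannot be dropped.

\begin{ex}
\label{ex7}
Let $a=x^2+31$ and $d=x^2+32$. Then $\qf{a,ad}\not\subseteq6\qf1$.
\end{ex}

\begin{proof}
Suppose that $\qf{a,ad}\subseteq6\qf1$, so that $\qf{1,1,a,ad}\subseteq\pi$. The form $\qf{1,1,a}$ is a neighbour of $\rho=\qf{1,1,a,a}$. By (Q1), $\pi\cong\rho\perp t\rho$ for some $t\in F^\times$. After cancelling $\qf{1,1,a}$ and multiplying by $a$, we see that the smooth affine quadric
$$u^2+t\rho(\bv)=d$$
has an $F$-point.

Firstly, we choose a convenient point. Over the completion of $F$ at $a$, whose residue field is $\QQ(\sqrt{-31})$, the form $\pi$ is hyperbolic. There $t\rho\cong-\rho$, so the quadric has a point with $u=(a^{-1}+ad)/2$. Over $\QQ((1/x))$, both $a$ and $d$ are squares. There $t\rho\cong4\qf1$, so the quadric has a point with $u=0$. By (Q5), it has an $F$-point with $u=U/V$, where $U,V\in\QQ[x]$ are coprime,
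$$a\mid V\qquad\text{and}\qquad\deg U\le m:=\deg V.$$
The nonzero polynomial $c=dV^2-U^2$ is represented by $t\rho$, hence $\pi\cong\rho\perp c\rho$. In particular $c\ge0$ on $\RR$, so $V$ has no real roots and $m$ is even. Moreover, $c$ is prime to $a$, and the second residues of $\pi$ vanish. Therefore the quaternion algebra $(-1,-a(\xi))$ splits over $\QQ(\xi)$ whenever $\xi$ is a root of $c$ of odd multiplicity.

Secondly, we parametrize the conic $y^2=d$ by
$$x=\tfrac12(s-32/s),\qquad y=\tfrac12(s+32/s).$$
With $f(s)=s^2-2s+32$, we have that $y-1=f(s)/2s$, $y+1=f(-s)/2s$ and $a=f(s)f(-s)/4s^2$. Write
$$z(s):=U(x)+V(x)y=\lambda s^{-m-1}Z(s),$$
where $\lambda\in\QQ^\times$ and $Z\in\QQ[s]$ is monic of degree $2m+2$ with $Z(0)\ne0$. Let $\theta$ be a root of $Z$ of odd multiplicity and let $\xi=x(\theta)$. Since $U$ and $V$ are coprime, $V(\xi)\ne0$. If $y(\theta)=0$, then $d(\xi)=U(\xi)=0$ and $\xi$ is a simple root of $c$. If $y(\theta)\ne0$, then neither $dx/ds=y/s$ nor $U-Vy$ vanishes at $\theta$, and the identity $c=-z\cdot(U-Vy)$ shows that $\xi$ is again a root of $c$ of odd multiplicity.

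For a $p$-adic field $K$ and $w\in K^\times$, write $[w]_K$ for the Hilbert symbol $(-1,w)_K\in\{\pm1\}$. Recall that $[w]_K=[N_{K/\QQ_p}(w)]_{\QQ_p}$. We have proved that
\begin{equation}
\label{good}
[-f(\theta)f(-\theta)]_{\QQ_p(\theta)}=1
\end{equation}
for every $p$ and every root $\theta\in\overline\QQ_p$ of $Z$ of odd multiplicity.

Finally, let $\sigma,\tau=1\pm\sqrt{-31}$ be the roots of $f$. At these points $x=\pm\sqrt{-31}$ and $V(x)=0$. Therefore
$$\nu:=z(\sigma)z(\tau)=U(\sqrt{-31})\,U(-\sqrt{-31})$$
is a positive rational number. We will compute $[\nu]_{\QQ_p}$ for every $p$. The products below run over the roots of $Z$, counted with multiplicity. We group them according to the irreducible factors of $Z$ over $\QQ_p$. Factors of even multiplicity contribute squares and can be ignored.

Let $p$ be odd. We have that $\nu=\lambda^232^{-m-1}\prod f(\theta)$. If $|\theta|_p>1$, then $f(\theta)$ is a square in $\QQ_p(\theta)$. If $|\theta|_p\le1$, then one of $f(\pm\theta)$ is a unit, because $f(-\theta)-f(\theta)=4\theta$ and $f(0)=32$. Units have trivial symbol, so (\ref{good}) gives $[f(\theta)]_{\QQ_p(\theta)}=1$ in either case. Hence $[\nu]_{\QQ_p}=1$.

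Let $p=2$. Then $\sigma,\tau\in\QQ_2$, and we label them so that $v_2(\sigma)=1$ and $v_2(\tau)=4$. Since $x(-\sigma)=-x(\sigma)=x(\tau)$, we have that $z(\tau)=z(-\sigma)$. Therefore
$$\nu=\lambda^2(-\sigma^2)^{-m-1}\prod(\theta^2-\sigma^2).$$
As $m$ and the number of roots are even, $\nu$ equals $-\prod(1-\theta^2/\sigma^2)$ up to a square in $\QQ_2$. Now observe that
$$-f(\theta)f(-\theta)=\sigma^2\theta^2(1-\theta^2/\sigma^2)(1-\tau^2/\theta^2).$$
The product of $\theta^2/\sigma^2$ and $\tau^2/\theta^2$ has valuation $6$, so one of them has valuation at least $3$. The corresponding factor is a square in $\QQ_2(\theta)$. By (\ref{good}), both factors have trivial symbol. Hence $[\nu]_{\QQ_2}=[-1]_{\QQ_2}=-1$.

Since $\nu>0$, these values contradict Hilbert's reciprocity law.
\end{proof}

\begin{rem}
Over $\QQ_p$, the form $6\qf1$ contains two hyperbolic planes. Over $\QQ_p(x)$ it therefore contains every binary form. Over $\RR(x)$, both $a$ and $ad$ are sums of two squares. So no completion of $\QQ$ detects Example \ref{ex7}.
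\end{rem}

\section{Heights of lattices}
\label{sec5}

In this section and the next, $\Phi\colon\ZZ^N\times\ZZ^N\to\ZZ^R$ is a symmetric bilinear map, $R\ge1$, and $\Phi(\bu)=\Phi(\bu,\bu)$. We assume that there exists $\mu\in(0,1/4)$ such that
\begin{equation}
\label{stable}
\codim\spn\Phi(E_1,E_2)\le\mu\,(\codim E_1+\codim E_2)
\end{equation}
for all subspaces $E_1,E_2$ of $\RR^N$.

For $\alpha\in\RR^R$, define the symmetric matrix $\bM_\alpha$ by $\bv^T\bM_\alpha\bu=2\alpha\cdot\Phi(\bu,\bv)$. For $P\ge1$, define linear maps of $\RR^N\times\RR^N$ by
$$\bU_\alpha(\bu,\bv)=(\bu,\bv+\bM_\alpha\bu),\qquad\bD_P(\bu,\bv)=(\bu/P,P\bv).$$
They satisfy $\bD_P\bU_\alpha=\bU_{P^2\alpha}\bD_P$. If $\bT$ is an invertible linear map and $W$ is a subspace of dimension $j$, write $J(\bT,W)$ for the factor by which $\bT$ multiplies $j$-dimensional volume on $W$. It is $1$ if $j=0$.

Diagonalizing the form $|\bu|^2$ on $W$ gives an orthonormal basis $(\bu_i,\bv_i)$ of $W$ in which the $\bu_i$ are pairwise orthogonal, and hence so are the $\bv_i$. We call the numbers $|\bv_i|/|\bu_i|\in[0,\infty]$ the \textit{slopes} of $W$. The map $\bD_P$ multiplies them by $P^2$.

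\begin{lem}
\label{local}
For every $\varepsilon>0$ there exist arbitrarily large $P$ such that, for every subspace $W$ of $\RR^{2N}$,
$$\int_{[0,1)^R}J(\bD_P\bU_\beta,W)^{-2\mu}\,d\beta\le P^{2\mu N-2R+\varepsilon}.$$
\end{lem}

\begin{proof}
Take $P=L^{k/2}$ with integers $L\ge2$ and $k\ge1$. The constant $C$ and the implied constants below depend only on $\Phi$ and $\mu$. Let $j=\dim W$. For $l=-1,0,\ldots,k$, let $\kappa_l$ be the number of slopes of $\bU_\beta W$ which are at most $L^{-l}$. This sequence is nonincreasing, and there are at most $(2N+1)^{k+2}$ possibilities for it. Fix one of them, and let $\Omega$ be the set of all $\beta\in[0,1)^R$ which produce it.

If a slope exceeds $L^{-l}$ for exactly $h$ of the values $l=0,\ldots,k-1$, then $\bD_P$ maps the corresponding basis vector to a vector of length at least $L^h/(\sqrt2P)$. These images are orthogonal and $\bU_\beta^{-1}$ is bounded. Hence, for $\beta\in\Omega$,
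\begin{equation}
\label{jac}
J(\bD_P\bU_\beta,W)\gg\prod_{l=0}^{k-1}L^{(j-2\kappa_l)/2}.
\end{equation}

To estimate the measure of $\Omega$, divide $[0,1)^R$ successively into cubes of sides $L^{-1},\ldots,L^{-k}$. Call $l\in\{0,\ldots,k-1\}$ \textit{regular} if $\kappa_{l-1}=\kappa_{l+1}$. At most $4N$ values of $l$ are not regular. We claim that, if $l$ is regular, then each cube of side $L^{-l}$ contains $O(L^{\mu(N+j-2\kappa_l)})$ cubes of side $L^{-l-1}$ which meet $\Omega$.

Fix $\beta\in\Omega$ in the given cube, and put $A=\bD_{L^{l/2}}\bU_\beta W$. Of its slopes, $\kappa_l$ are at most $1/L$ and the others exceed $L$. Let $E$ be spanned by the $\bu_i$ with small slope, and $G$ by the $\bv_i$ with large slope. Then $\dim E=\kappa_l$, $\dim G=j-\kappa_l$, and $A$ is within $O(1/L)$ of $E\times G$ in the Grassmannian. Any other $\beta'\in\Omega$ in the same cube gives subspaces $A',E',G'$ of the same dimensions, and $A'=\bU_\gamma A$ for the bounded vector $\gamma=L^l(\beta'-\beta)$. So $\bU_\gamma(E\times G)$ is within $O(1/L)$ of $E'\times G'$. Since $\bU_\gamma$ fixes $0\times G$ and $\dim G=\dim G'$, the space $G'$ is within $O(1/L)$ of $G$. For a unit vector $\bu\in E$, it follows that $\bM_\gamma\bu$ is within $O(1/L)$ of $G$. In other words, the bilinear form $\gamma\cdot\Phi$ has norm $O(1/L)$ on $E\times G^\perp$.

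By (\ref{stable}), the kernel of the linear map $\gamma\mapsto(\gamma\cdot\Phi)|_{E\times G^\perp}$ has dimension at most $r=\lfloor\mu(N+j-2\kappa_l)\rfloor$. The claim is trivial if $r\ge R$. Otherwise, the $R-r$ largest singular values of this map are positive. By the compactness of the Grassmannians, they are bounded below independently of $E$ and $G$. Hence all our vectors $\gamma$ lie within $O(1/L)$ of one subspace of dimension $r$. This proves the claim.

For the remaining values of $l$ we use the trivial bound $L^R$. Since $N+j-2\kappa_l\ge0$, the measure of $\Omega$ is at most
$$C^kL^{4NR}\prod_{l=0}^{k-1}L^{\mu(N+j-2\kappa_l)-R}.$$
When we combine this with (\ref{jac}), the numbers $j$ and $\kappa_l$ cancel. Summing over all $\Omega$ and enlarging $C$, we see that the integral is at most $C^kL^{4NR}P^{2\mu N-2R}$. Now choose $L$ with $C\le L^{\varepsilon/4}$, and then any sufficiently large $k$.
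\end{proof}

For a subgroup $\Delta$ of a lattice $\Lambda\subseteq\RR^{2N}$, let $|\Delta|$ be its covolume in its real span, with $|0|=1$. The \textit{height} of $\Lambda$ is $\hgt\Lambda=\max_\Delta|\Delta|^{-1}$. We consider the lattices
$$\Lambda(\alpha,P)=\bD_P\bU_\alpha\ZZ^{2N},\qquad\alpha\in\TT:=\RR^R/\ZZ^R.$$
The proof of the next proposition adapts the argument of \cite[Section 5]{emm}.

\begin{prop}
\label{moment}
For every $\varepsilon>0$ and all $P\ge1$,
$$\int_\TT\big(\hgt\Lambda(\alpha,P)\big)^{2\mu}\,d\alpha\ll_\varepsilon P^{2\mu N-2R+\varepsilon}.$$
\end{prop}

\begin{proof}
Take $P_0>1$ as in Lemma \ref{local} for $\varepsilon/2$, so large that $2N+1\le P_0^{\varepsilon/2}$. Write $\bT_\beta=\bD_{P_0}\bU_\beta$ for $\beta\in[0,1)^R$. Pick $c>1$ such that $c^{-1}\le J(\bT_\beta,W)\le c$ for all $\beta$ and $W$, and pick $K>c^2$. For a primitive subgroup $\Delta$ of rank $j$, put $\phi(\Delta)=K^{j^2}/|\Delta|$. Let $f(\Lambda)$ be the maximum of $\phi$ on the primitive subgroups of $\Lambda$. Then $f$ and $\hgt$ agree up to bounded factors.

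We have that $|\Delta\cap\Delta'|\,|\Delta+\Delta'|\le|\Delta|\,|\Delta'|$; see \cite[Lemma 5.6]{emm}. Suppose that neither of the primitive subgroups $\Delta,\Delta'$ contains the other. If $j,j',i$ are the ranks of $\Delta,\Delta',\Delta\cap\Delta'$, then
$$i^2+(j+j'-i)^2-j^2-j'^2=2(j-i)(j'-i)\ge2.$$
Therefore $\phi(\Delta)\phi(\Delta')\le K^{-2}f(\Lambda)^2$. It follows that the primitive subgroups with $\phi(\Delta)>f(\Lambda)/K$ form a chain, which has at most $2N+1$ members.

If $\bT_\beta\Delta$ maximizes $\phi$ on $\bT_\beta\Lambda$, then $\phi(\Delta)\ge f(\Lambda)/c^2$, so $\Delta$ belongs to this chain. Applying Lemma \ref{local} to the span of each member, we get
$$\int_{[0,1)^R}f(\bT_\beta\Lambda)^{2\mu}\,d\beta\le P_0^{2\mu N-2R+\varepsilon}f(\Lambda)^{2\mu}.$$
Now $\bT_\beta\Lambda(\alpha,P)=\Lambda(\alpha+\beta/P^2,P_0P)$. Integrating over $\alpha\in\TT$ and using induction, we obtain the proposition for the powers of $P_0$. Changing $P$ by a factor of at most $P_0$ changes the height by a bounded factor, so it holds for all $P$.
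\end{proof}

\section{Systems of quadratic equations}
\label{sec6}

A zero of $\Phi$ is \textit{nonsingular} if the differential of $\Phi$ at this zero has rank $R$. Once Proposition \ref{moment} is available, the following theorem is proved along the classical lines of \cite{bi}.

\begin{thm}
\label{hasse}
Suppose that $\Phi$ satisfies (\ref{stable}) with $\mu<1/4$. If $\Phi$ has nonsingular zeros over $\RR$ and over every $\QQ_p$, then it has a nontrivial zero over $\QQ$.
\end{thm}

\begin{proof}
Choose a smooth function $w\ge0$ with compact support, which is positive at a nonsingular real zero and on whose support $\Phi$ is a submersion. In particular $w(0)=0$. With $e(t)=\exp(2\pi it)$, put
$$S(\alpha)=\sum_{\bv\in\ZZ^N}w(\bv/P)\,e(\alpha\cdot\Phi(\bv)).$$
It suffices to show that $\int_\TT S(\alpha)\,d\alpha>0$ for large $P$.

By (\ref{stable}) with $E_1=E_2=\RR^N$, the map $\alpha\mapsto\bM_\alpha$ is injective. So there is a fixed integer $D\ge1$ such that every coordinate of $D\alpha$ is a fixed integer combination of the entries of $\bM_\alpha$.

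Firstly, we bound $S$. Let $\nu(\alpha)$ be the number of points of $\Lambda=\Lambda(\alpha,P)$ in the closed unit ball. Squaring $S$ and applying Poisson summation to the inner sum, we get
\begin{align*}
|S(\alpha)|^2&\le\sum_{\bu}\Big|\sum_{\bv}w\Big(\frac{\bv+\bu}P\Big)w\Big(\frac\bv P\Big)e(\bv^T\bM_\alpha\bu)\Big|\\
&\ll P^N\sum_{\bw\in\Lambda}(1+|\bw|)^{-2N-1}\ll P^N\nu(\alpha).
\end{align*}
Here we used that only $|\bu|\ll P$ contribute, and that a set of diameter one contains at most $\nu(\alpha)$ points of $\Lambda$. By the theory of successive minima, $\nu(\alpha)\ll\hgt\Lambda$. So Proposition \ref{moment} gives
\begin{equation}
\label{mean}
\int_\TT|S(\alpha)|^{4\mu}\,d\alpha\ll_\varepsilon P^{4\mu N-2R+\varepsilon}.
\end{equation}

Put $\eta=1/(2R+4)$ and $\delta=\eta/(2N^2)$. The major arcs $\mathfrak M$ consist of the points $\ba/q+\beta/P^2$ with $q\le P^\eta$, $\gcd(q,\ba)=1$ and $|\beta|\le P^\eta$. For large $P$ they are disjoint.

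Suppose that $\nu(\alpha)\ge P^{N-\delta}$, and let $m$ be an entry of the $j$-th column of $\bM_\alpha$. At least $P^{N-\delta}$ integer vectors $\bu$ satisfy $|\bu|\le P$ and have $\bM_\alpha\bu$ within $1/P$ of $\ZZ^N$. Some line parallel to the $j$-th axis contains $\gg P^{1-\delta}$ of them. Taking differences, we find $\gg P^{1-\delta}$ integer points in the parallelogram
$$|s|\le2P,\qquad|t+ms|\le2/P.$$
Its area is $16$, so it would contain only $O(1)$ integer points if two of them were linearly independent. For large $P$ they are therefore multiples of one point $(s_0,t_0)$, and $0<s_0\ll P^\delta$, $|t_0+ms_0|\ll P^{\delta-2}$. Multiplying $D$ by these numbers $s_0$ for all $N^2$ entries, we obtain an integer $q\ll P^{N^2\delta}$ such that $q\alpha$ is within $O(P^{N^2\delta-2})$ of $\ZZ^R$. Hence $\alpha\in\mathfrak M$ for large $P$. Thus $|S(\alpha)|\ll P^{N-\delta/2}$ outside $\mathfrak M$. Since $4\mu<1$, it follows from (\ref{mean}) that
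$$\int_{\TT\setminus\mathfrak M}|S(\alpha)|\,d\alpha=o(P^{N-2R}).$$

Secondly, we consider the major arcs. Splitting the sum into residue classes modulo $q\le P$ gives
\begin{equation}
\label{major}
S(\ba/q+\beta/P^2)=P^NG(\ba/q)I(\beta)+O\big(q(1+|\beta|)P^{N-1}\big),
\end{equation}
where
$$G(\ba/q)=q^{-N}\sum_{\bv\bmod q}e(\ba\cdot\Phi(\bv)/q),\qquad I(\beta)=\int w(\bv)e(\beta\cdot\Phi(\bv))\,d\bv.$$
The integral of the error term over $\mathfrak M$ is $O(P^{N-2R+(2R+3)\eta-1})=o(P^{N-2R})$. The function $I$ is the Fourier transform of the image of the measure $w(\bv)\,d\bv$ under $\Phi$. This image has a smooth, compactly supported density which is positive at $0$. So $I$ is integrable and $\mathfrak J=\int I(\beta)\,d\beta>0$.

Finally, we show that $\mathfrak S=\sum G(\ba/q)$, where the sum is over $\QQ^R/\ZZ^R$, converges absolutely. Squaring shows that $|G(\ba/q)|^{-2}$ is at least the order of the image of $\bM_\ba$ modulo $q$. The greatest common divisor of $q$ and the entries of $\bM_\ba$ divides $D$, so $|G(\ba/q)|\ll q^{-1/2}$. Next, fix a large constant $A$, take $Q\ge2$, and apply (\ref{mean}) and (\ref{major}) with $P=Q^A$. On the disjoint sets given by $q\le Q$ and $|\beta|\le c$, where $c>0$ is a small constant, we have that $|G(\ba/q)|\ll P^{-N}|S(\alpha)|+Q/P$. Therefore
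$$\sum_{q\le Q}\sum_\ba|G(\ba/q)|^{4\mu}\ll_\varepsilon Q^{A\varepsilon}+Q^{R+1}(Q/P)^{4\mu}\ll Q^{A\varepsilon}.$$
The terms with $Q/2<q\le Q$ thus contribute $O(Q^{A\varepsilon-(1-4\mu)/2})$ to $\sum|G(\ba/q)|$. For small $\varepsilon$, this proves absolute convergence.

By multiplicativity, $\mathfrak S$ is the absolutely convergent product of the numbers
$$\lim_{k\to\infty}p^{-k(N-R)}\#\{\bv\bmod p^k\mid\Phi(\bv)\equiv0\bmod p^k\}.$$
Each of them is positive, by Hensel's lemma applied to a nonsingular zero in $\ZZ_p^N$. Hence $\mathfrak S>0$ and $\int_\TT S(\alpha)\,d\alpha=(\mathfrak S\mathfrak J+o(1))P^{N-2R}$.
\end{proof}

\section{Forms of dimension nine}
\label{sec7}

Let $a_1,\ldots,a_8,-a_9\in\ZZ[x]$ be positive polynomials without multiple roots, such that no complex number is a root of more than four of them. Write $\deg a_i=2e_i$ and $e=\max e_i$. Over a given field, let $V_j$ be the space of polynomials of degree at most $j$. For $d\ge e$, put
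$$H_d=\bigoplus_{i=1}^9V_{d-e_i},\qquad\Phi(\bu,\bv)=\sum_{i=1}^9a_iu_iv_i.$$
We denote by $\Phi_d$ the restriction of $\Phi$ to $H_d$, with values in $V_{2d}$. In the monomial bases, it is a system of $2d+1$ integral quadratic forms. A zero $\bu$ of $\Phi_d$ is nonsingular iff $\Phi(\bu,H_d)=V_{2d}$. In this section we verify the hypotheses of Theorem \ref{hasse}.

\begin{lem}
\label{verify}
If $d\ge54e+9$, then $\Phi_d$ satisfies (\ref{stable}) with $\mu=4/17$.
\end{lem}

\begin{proof}
Let $E_1,E_2$ be real subspaces of $H_d$. Let $\Gamma$ be the space of functionals on $V_{2d}$ which vanish on $\Phi(E_1,E_2)$, and let $r=\dim\Gamma$. Put
\begin{align*}
A_i&=\{u_i\mid\bu\in E_1,\ u_l=0\text{ for all }l>i\},\\
B_i&=\{v_i\mid\bv\in E_2,\ v_l=0\text{ for all }l<i\},
\end{align*}
and let $c_i$ be the sum of the codimensions of $A_i$ and $B_i$ in $V_{d-e_i}$. Then $\sum c_i=\codim E_1+\codim E_2$, and $\Gamma$ vanishes on $a_iA_iB_i$.

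Let $\Gamma_i$ consist of the elements of $\Gamma$ which vanish on $a_iV_{2d-2e_i}$. If $A_i$ and $B_i$ are nonzero, then comparing degrees shows that the span of $A_iB_i$ has dimension at least $\dim A_i+\dim B_i-1$. So its codimension in $V_{2d-2e_i}$ is at most $c_i$, and therefore $r-\dim\Gamma_i\le c_i$. If $A_i$ or $B_i$ is zero, then $c_i>d-e$. In all cases,
$$c_i\ge\min(r-\dim\Gamma_i,\ d-e).$$

Over $\CC$, the elements of $\Gamma_i$ are linear combinations of the evaluations at the roots of $a_i$. The evaluations at the distinct roots of $a_1\cdots a_9$ are linearly independent on $V_{2d}$. Order these roots, and call a root a pivot if it is the last one to occur in some such combination belonging to $\Gamma\otimes\CC$. There are at most $r$ pivots, and at least $\dim\Gamma_i$ of them are roots of $a_i$. Hence $\sum\dim\Gamma_i\le4r$.

If $r\le d-e$, it follows that $\sum c_i\ge9r-4r=5r$. If $r>d-e$, we use $\dim\Gamma_i\le2e$ to get $\sum c_i\ge9(d-3e)\ge\frac{17}4(2d+1)\ge\frac{17}4r$.
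\end{proof}

\begin{lem}
\label{smooth}
Let $K$ be a field of characteristic zero. Suppose that:
\begin{enumerate}
\item $\qf{a_1,\ldots,a_9}$ is isotropic over $K(x)$,
\item $\qf{a_4(0),\ldots,a_9(0)}$ is isotropic over $K$,
\item for every root $\xi$ of $a_1\cdots a_9$, all forms of dimension five over $K(\xi)$ are isotropic.
\end{enumerate}
Then $\Phi_d$ has a nonsingular zero over $K$ for some $d$.
\end{lem}

\begin{proof}
Put $m=3e+1$. By (2) and Hensel's lemma, the equation $\Phi(\bu)=0$ has a solution over $K[[x]]$ with $(u_1,u_2,u_3)=(1,x^m,x^{2m})$. At every irreducible factor of $a_1\cdots a_9$, at least five of the $a_i$ are units. By (3), there is an integral solution over the completion for which some $a_iu_i$ is a unit. By (1) and (Q5), we can approximate these points of the projective quadric by a solution $\bu\in K[x]^9$ with coprime entries. Then the polynomials $f_i=a_iu_i$ have no common root, and $f_1,f_2,f_3$ have orders $0,m,2m$ at $x=0$.

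Let $d=\max(e_i+\deg u_i)$, which exceeds $e$, and view $f_i$ as a binary form of degree $d+e_i$. By the choice of $d$, these forms have no common zero at infinity either. Suppose that a nonzero functional on the binary forms of degree $2d$ vanishes on $\Phi(\bu,H_d)$. Then all the $f_i$ belong to its apolar ideal. By Sylvester's theorem \cite[Theorem 1.44]{ik}, this ideal is generated by two nonconstant forms $F_1,F_2$ with $\deg F_1\le\deg F_2$ and $\deg F_1+\deg F_2=2d+2$. The $f_i$ are not all divisible by $F_1$, so $\deg F_2\le d+e$. Hence
$$f_i=p_iF_1+q_iF_2,\qquad\deg p_i\le2e,\quad\deg q_i\le e.$$
By Cramer's rule, there is a nontrivial relation $c_1f_1+c_2f_2+c_3f_3=0$ with polynomials $c_i$ of degree at most $3e<m$. Its nonzero terms have distinct orders at $x=0$, a contradiction.
\end{proof}

\begin{lem}
\label{raise}
Let $K=\QQ_p$ and $\delta=1$, or let $K=\RR$ and $\delta=2$. If $\Phi_d$ has a nonsingular zero over $K$, then so does $\Phi_{d+\delta}$.
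\end{lem}

\begin{proof}
Let $\bu$ be the given zero. Choose an irreducible $h\in K[x]$ of degree $\delta$ which is prime to $a_1\cdots a_9$, and denote reduction modulo $h$ by a bar. Since $\Phi(\bu,H_d)=V_{2d}$, we have that $\bar\bu\ne0$ and $\Phi(\bu,H_{d+\delta})=V_{2d+\delta}$.

The space $T=\{\bw\in H_{d+\delta}\mid\Phi(\bu,\bw)=0\}$ maps onto $\bar\bu^\perp$. Namely, lift an element of $\bar\bu^\perp$ to a vector $\bw_0$ with entries of degree less than $\delta$. Then $\Phi(\bu,\bw_0)=h\Phi(\bu,\bw_1)$ for some $\bw_1\in H_d$, and $\bw_0-h\bw_1\in T$.

The form induced on $\bar\bu^\perp/\qf{\bar\bu}$ has dimension seven over $\QQ_p$ or $\CC$, so it is isotropic. Hence there is $\bw\in T$ such that $\bar\bw$ is isotropic and is not a multiple of $\bar\bu$. Consider the maps $\Psi_t\colon T\times H_{d+\delta}\to V_{2d+2\delta}$, $t\in K$, given by
$$\Psi_t(\bv,\bv')=\Phi(\bv+t\bv')+2h\Phi(\bu,\bv').$$
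Since $h$ divides $\Phi(\bw)$, the map $\Psi_0$ has a zero $(\bw,\bw')$. Its differential there is surjective. Indeed, varying $\bv'$ gives all multiples of $h$, and varying $\bv$ gives all residues modulo $h$, because $\bar\bw$ is not orthogonal to $\bar\bu^\perp$. By the implicit function theorem, $\Psi_t$ has a zero with surjective differential for some small $t\ne0$. As $t^2\Psi_t(\bv,\bv')=\Phi(h\bu+t\bv+t^2\bv')$, this gives a nonsingular zero of $\Phi_{d+\delta}$.
\end{proof}

\begin{prop}
\label{everywhere}
There exist arbitrarily large $d$ such that $\Phi_d$ has nonsingular zeros over $\RR$ and over every $\QQ_p$.
\end{prop}

\begin{proof}
By (Q4) and (Q6), Lemma \ref{smooth} applies to every $\QQ_p$. It also applies to $\RR$, because the $a_i$ have no real roots and $a_9$ is negative. Let $d_p$ be the least $d$ for which $\Phi_d$ has a nonsingular zero over $\QQ_p$. By Lemma \ref{raise}, it suffices to show that the numbers $d_p$ are bounded.

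Suppose that $d_p\to\infty$ along a sequence of primes. Let $K$ be a nonprincipal ultraproduct of the corresponding fields $\ZZ/p\ZZ$. It has characteristic zero, and it is a $C_1$-field by the theorems of Chevalley and \L o\'s. So its finite extensions are $C_1$ and $K(x)$ is $C_2$; see \cite[Chapter 5]{pf}. Thus forms of dimension three, respectively five, over these fields are isotropic. By Lemma \ref{smooth}, some $\Phi_d$ has a nonsingular zero over $K$. It then has a nonsingular zero modulo infinitely many primes $p$ of our sequence. For these primes $d_p\le d$ by Hensel's lemma, a contradiction.
\end{proof}

\section{Representation theorems}
\label{sec8}

We can now prove the results announced in the Introduction.

\begin{thm}
\label{universal}
Every positive form of dimension eight over $\QQ(x)$ represents every positive polynomial.
\end{thm}

\begin{proof}
Positive forms are anisotropic. So it suffices to show that $\qf{a_1,\ldots,a_9}$ is isotropic whenever $a_1,\ldots,a_8,-a_9\in\ZZ[x]$ are positive polynomials without multiple roots. If a positive irreducible polynomial divides at least five of the $a_i$, we multiply the form by it and remove square factors. It then divides at most four of them, and the other irreducible factors are not affected. After finitely many steps, we are in the setting of Section \ref{sec7}. By Lemma \ref{verify} and Proposition \ref{everywhere}, Theorem \ref{hasse} applies to some $\Phi_d$. A nontrivial rational zero of $\Phi_d$ is an isotropic vector.
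\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Example \ref{ex7}, Corollary \ref{nine} and Lemma \ref{reduction} give
$$7\le g(2)\le g(3)-1\le g(4)-2\le7,$$
which is assertion (1).

By Example \ref{ex12} and Lemma \ref{reduction}, $g(n)\ge n+7$ for $n\ge5$. Conversely, we show by induction on $n\ge0$ that $\qf{f_1,\ldots,f_n}\subseteq(n+7)\qf1$ for all positive polynomials $f_i$. The case $n=0$ is trivial. For $n\ge1$, the induction hypothesis gives
$$\qf{f_1,\ldots,f_{n-1}}\perp\psi\cong(n+7)\qf1$$
for some form $\psi$, which is positive of dimension eight. By Theorem \ref{universal}, $\psi$ represents $f_n$. This proves assertion (2). The last claim is assertion (1) of Lemma \ref{reduction}.
\end{proof}

Cutting $\bB$ into square blocks, we obtain the exact number of hermitian squares needed in the matrix ring itself.

\begin{cor}
The least $k$ such that every positive semidefinite $n\times n$ matrix over $\QQ[x]$ equals $\sum_{i=1}^k\bB_i^T\bB_i$ with $\bB_i\in\QQ[x]^{n\times n}$ is $\lceil g(n)/n\rceil$. It is $5$ for $n=1$, $4$ for $n=2$, $3$ for $3\le n\le6$, and $2$ for $n\ge7$.
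\end{cor}

As in \cite{frs}, bounds for $g(n)$ also give bounds for Pythagoras numbers of affine curves, which may be singular.

\begin{cor}
If a commutative $\QQ[x]$-algebra is generated by $n$ elements as a $\QQ[x]$-module, then every sum of squares in it is a sum of $n+7$ squares. For $n\le4$ it is a sum of $n+5$ squares.
\end{cor}

\begin{proof}
If $\bw$ is the column of generators, then a sum of squares has the form $\bw^T\bA\bw$ for a positive semidefinite matrix $\bA$ over $\QQ[x]$. Apply Theorems \ref{thma} and \ref{thmb} to $\bA$.
\end{proof}

\end{document}
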